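\documentclass[11pt]{amsproc}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\bbQ}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Irreducibility of truncations of $E$-functions and arithmetic Gevrey series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the truncations of an $E$-function, or of any holonomic arithmetic Gevrey series of nonzero order, have a bounded number of irreducible factors, each of which either belongs to a fixed finite list or has degree proportional to the length of the truncation.
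This yields a general criterion for the irreducibility of all sufficiently long truncations, and so answers a question of Katz in asymptotic form.
\end{abstract}
\maketitle

\section{Introduction}
Let $K\subset\bbC$ be a number field, and let
\[
f(x)=\sum_{k=0}^{\infty}c_kx^k\in K[[x]],\qquad f_n(x)\coloneqq\sum_{k=0}^nc_kx^k.
\]
The series $f$ is \emph{holonomic} if it satisfies a nontrivial linear differential equation over $K(x)$.
Following Andr\'e \cite{Andre}, we call it an \emph{arithmetic Gevrey series of order} $s\in\bbQ$ if, for some $C\geq1$, the numbers $u_k\coloneqq c_k/(k!)^s$ have two properties: all conjugates of $u_k$ have absolute value at most $C^{k+1}$, and $u_0,\dots,u_k$ have a common denominator at most $C^{k+1}$.
The holonomic series of order $-1$ are Siegel's \emph{$E$-functions}.
A hypergeometric series ${}_iF_j$ with rational parameters has order $i-j-1$, and Euler's divergent series $\sum k!\,x^k$ has order $1$.

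Our first result needs no further hypothesis on the coefficients.
\begin{theorem}\label{thm:degree}
Let $f\in K[[x]]$ be a holonomic arithmetic Gevrey series of nonzero order which is not a polynomial.
There are a finite set $\Sigma\subset\Qbar$ and a constant $\eta_0>0$ such that, for all large $n$, every root of $f_n$ outside $\Sigma$ has degree at least $\eta_0n$ over $K$.
Moreover, the number of irreducible factors of $f_n$, counted with multiplicity, is bounded independently of $n$.
\end{theorem}
The order must be nonzero, as $1/(1-x)$ shows.
The set $\Sigma$ is also needed: for $f=(1+x)\cosh x$, every truncation of odd degree vanishes at $-1$.

A single well-placed prime now gives irreducibility.
Put $\kappa\coloneqq\ord_0f$, and let $\fd_n$ be the ideal of integers $z$ of $K$ such that $zf_n/c_\kappa$ has integral coefficients.
\begin{theorem}\label{thm:main}
Let $f$ be as in Theorem~\ref{thm:degree} and of negative order, so that $f$ is entire.
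Assume that
\begin{equation}\label{eq:P}\tag{P}
\parbox{0.85\textwidth}{for every $\eta\in(0,1)$ and all large $n$, some prime ideal of $K$ divides $\fd_n$ exactly once and does not divide $\fd_{\lfloor(1-\eta)n\rfloor}$.}
\end{equation}
Then, for all large $n$, we have $f_n=D_nG_n$ in $K[x]$, where $G_n$ is irreducible over $K$, the degree of $D_n$ is bounded, and $f/D_n$ is entire.
If $f$ has no algebraic zero, or if $c_0\neq0$ and $c_{k+1}/c_k\to0$, then $f_n$ itself is irreducible over $K$ for all large $n$.
\end{theorem}
\begin{corollary}\label{cor:examples}
The following statements hold for all sufficiently large $n$.
\begin{enumerate}
\item Let $f=\sum_iQ_i(x)e^{\omega_ix}\in K[[x]]$, with distinct $\omega_i\in\Qbar$ and nonzero $Q_i\in\Qbar[x]$, and suppose that $f$ is not a polynomial.
Then $f_n$ is an irreducible polynomial $G_n\in K[x]$ times a divisor of $x^\kappa\gcd_i(Q_i)$.
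If $f(0)\neq0$ and $\sum_i\omega_iQ_i(0)\neq0$, the Galois group of $G_n$ over $K$ is alternating or symmetric.
\item Let $f=\sum a_kx^k/k!$ be an $E$-function with $a_k\in\bbZ$, $a_0a_1\neq0$, and $a_p\equiv a_1\pmod p$ for all large primes $p$.
Then $f_n=D_nG_n$ as in Theorem~\ref{thm:main}, and the Galois group of $G_n$ over $\bbQ$ is alternating or symmetric.
\item For $a,b\in\bbQ\setminus\bbZ_{\leq0}$, the truncation $f_n$ of Kummer's function $f={}_1F_1(a;b;x)$ is irreducible over $\bbQ$.
\end{enumerate}
\end{corollary}
Part (2) applies when $a_k$ is the constant term of the $k$th power of an integral Laurent polynomial with nonzero constant term; such sequences are holonomic by \cite{Lipshitz}.
For the Franel numbers $\sum_i\binom ki^3$ and the Ap\'ery numbers $\sum_i\binom ki^2\binom{k+i}i^2$, the ratio $a_{k+1}/a_k$ converges, so $f_n$ itself is irreducible for large $n$.

As reported by Chambert-Loir \cite{ChambertLoir}, Katz asked for general conditions on a power series that make its truncations irreducible.
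Theorem~\ref{thm:main} gives such conditions, up to finitely many truncations.
These exceptions are unavoidable, since the hypotheses survive any change of finitely many coefficients.
The question grew out of the following result.
\begin{theorem}[Schur \cite{Schur1929}]
If $a_0,\dots,a_n\in\bbZ$, $n\geq1$ and $|a_0|=|a_n|=1$, then $\sum_{k=0}^na_kx^k/k!$ is irreducible over $\bbQ$.
\end{theorem}
The condition on the leading coefficient was later relaxed.
\begin{theorem}[Filaseta \cite{Filaseta1996}]
The same conclusion holds if $|a_0|=1$ and $0<|a_n|<n$, unless $(|a_n|,n)$ is $(5,6)$ or $(7,10)$.
\end{theorem}
For an $E$-function, $a_n$ is typically exponentially large, and these theorems do not apply.
Many individual series have been studied; see the survey \cite{RPM} and the recent paper \cite{Weinbaum}.
Katz and Rivin \cite{KatzRivin} collect speculations and computer evidence for general series.
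The closest general theorem known to us is due to Chambert-Loir \cite{ChambertLoir}.
For $p$-adic series of finite positive radius of convergence, and under a condition on the coefficients, he shows that the \emph{largest} degree of an irreducible factor of $f_n$ tends to infinity.
For our class of series, Theorem~\ref{thm:degree} bounds the degree of \emph{every} nonexceptional factor linearly from below.

The proof compares two estimates for the height of a suitably rescaled root.
If the root has degree $d$, all the primes between a constant multiple of $d$ and $n$ contribute to this height, which is therefore $\gg\log(n/d)$.
In the other direction, we use the auxiliary functions of Siegel and Shidlovskii \cite{Shidlovskii} at all places at once, as in Bombieri's method of global relations \cite{Bombieri}.
Pad\'e-type constructions were used to bound the heights of roots in other families by Beukers \cite{Beukers} and by Amoroso, Masser and Zannier \cite{AMZ}.
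Obtaining a large factor from a prime near $n$ goes back to Schur; our Newton polygon version follows Coleman \cite{Coleman} and Filaseta \cite{Filaseta1995}.

We do not know whether \eqref{eq:P} can be removed from Theorem~\ref{thm:main}, and we make no attempt to decide between the alternating and the symmetric group.

\section{Tools of the trade}
Until the end of the proof of Theorem~\ref{thm:degree}, and again in Section~\ref{sec:claim}, $f$ is a series as in that theorem, of order $s\neq0$, satisfying a linear differential equation of order $r\geq1$.
The integer $n$ is large, and
\[
\lambda\coloneqq(n!)^{-s/n}.
\]
Implied constants may depend on $f$, on $K$ and on other data fixed in advance, but never on $n$ or on a root of $f_n$.

\subsection{A rescaled height}
Take a number field $L$ containing all the numbers under discussion.
For a place $v$ of $L$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $w_v\coloneqq[L_v:\bbQ_v]/[L:\bbQ]$.
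Set $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise.
The Weil height is
\[
h(z_1,\dots,z_j)\coloneqq\sum_vw_v\log\max(1,|z_1|_v,\dots,|z_j|_v).
\]
For $z\neq0$, the product formula gives $h(z)=h(1/z)=\frac12\sum_vw_v\bigl|\log|z|_v\bigr|$.

For a polynomial $P=\sum p_kx^k$, define $\|P\|_v$ to be $\sum_k|p_k\lambda^k|_v$ if $v$ is archimedean and $\max_k|p_k\lambda^k|_v$ otherwise.
For a finite family $\mathcal P$ of polynomials, put
\[
H(\mathcal P)\coloneqq\sum_vw_v\log\max\Bigl(1,\max_{P\in\mathcal P}\|P\|_v\Bigr).
\]
The norms $\|\cdot\|_v$ are submultiplicative, and the following rules are immediate.
\begin{itemize}
\item[(H1)] $H(\mathcal P\cup\mathcal Q)\leq H(\mathcal P)+H(\mathcal Q)$.
If each member of $\mathcal Q$ is a sum of at most $t$ terms, each of which is, up to sign, a product of at most $j$ members of $\mathcal P$, then $H(\mathcal Q)\leq jH(\mathcal P)+\log t$.
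\item[(H2)] We have $h(\lambda)\leq|s|\log n$, so a fixed polynomial $P$ has $H(P)=O(\log n)$.
\item[(H3)] If $\deg P\leq n$, then $\|P'\|_v\leq n^{\epsilon_v}|\lambda|_v^{-1}\|P\|_v$.
\end{itemize}
The point of rescaling by $\lambda$ is that it lowers the height of $f_n$ from order $n\log n$ to order $n$.
\begin{lemma}\label{lem:size}
For each fixed $\Psi\in K[x,y_0,\dots,y_{r-1}]$, we have
\[
H\bigl(\Psi(x,f_n,f_n',\dots,f_n^{(r-1)})\bigr)=O(n).
\]
\end{lemma}
\begin{proof}
By (H1)--(H3), it is enough to show that $H(f_n)=O(n)$.
For $0\leq k\leq n$, write $c_k\lambda^k=u_k\tau_k^s$ with $\tau_k\coloneqq k!/(n!)^{k/n}$.
The definition of an arithmetic Gevrey series gives $h(u_0,\dots,u_n)=O(n)$.
All conjugates of $\tau_k$ have absolute value $\tau_k$, and
\[
e^{-n}\leq k!/n^k\leq\tau_k\leq1.
\]
The $p$-adic valuation of $\tau_k$ is
\[
\sum_{i\geq1,\ p^i\leq n}\left(\left\lfloor\frac k{p^i}\right\rfloor-\frac kn\left\lfloor\frac n{p^i}\right\rfloor\right).
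\]
Each summand lies in $(-1,1)$, so this valuation is at most $\log n/\log p$ in absolute value, and it vanishes for $p>n$.
Consequently,
\[
H(f_n)\leq h(u_0,\dots,u_n)+|s|\bigl(n+\pi(n)\log n\bigr)+\log(n+1)=O(n).\qedhere
\]
\end{proof}
\begin{lemma}\label{lem:two}
Let $\alpha\in\Qbar^\times$ and $\Theta,\Theta^*\in\Qbar[x]$ satisfy
\[
\deg\Theta\leq\frac n4,\qquad\ord_0\Theta^*\geq\frac{3n}4,\qquad\Theta(\alpha)=\Theta^*(\alpha)\neq0.
\]
Then $h(\alpha/\lambda)\leq\frac2nH(\Theta,\Theta^*)$.
\end{lemma}
\begin{proof}
Put $\beta\coloneqq\alpha/\lambda$.
If $|\beta|_v\geq1$, then $|\Theta(\alpha)|_v\leq\|\Theta\|_v|\beta|_v^{n/4}$.
If $|\beta|_v<1$, then $|\Theta(\alpha)|_v=|\Theta^*(\alpha)|_v\leq\|\Theta^*\|_v|\beta|_v^{3n/4}$.
The product formula for $\Theta(\alpha)$ now gives
\[
0\leq H(\Theta,\Theta^*)+\frac n4h(\beta)-\frac{3n}4h(1/\beta)=H(\Theta,\Theta^*)-\frac n2h(\beta).\qedhere
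\]
\end{proof}

\subsection{The contribution of the primes up to $n$}
A number of small degree cannot ramify enough to have the same valuations as $\lambda$.
\begin{proposition}\label{prop:lower}
If $\alpha\in\Qbar^\times$ has degree $d$ over $K$, then
\[
h(\alpha/\lambda)\geq\frac{|s|}4\log\frac nd-O(1).
\]
\end{proposition}
\begin{proof}
Put $D\coloneqq[K:\bbQ]d$, and let $p$ be a prime with $2|s|D+1\leq p\leq n$.
Let $v_p$ be any extension of the $p$-adic valuation to $\Qbar$, with $v_p(p)=1$.
Since $n/(2p)\leq v_p(n!)\leq n/(p-1)$, we have
\[
\frac{|s|}{2p}\leq|v_p(\lambda)|\leq\frac1{2D}.
\]
Ramification indices in $\bbQ(\alpha)$ are at most $D$, so either $v_p(\alpha)=0$ or $|v_p(\alpha)|\geq1/D$.
In both cases $|v_p(\alpha/\lambda)|\geq|v_p(\lambda)|$.
Summing over all these places, we find
\[
2h(\alpha/\lambda)\geq\frac{|s|}2\sum_{2|s|D+1\leq p\leq n}\frac{\log p}p,
\]
and Mertens's estimate completes the proof.
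\end{proof}

\subsection{The lemmas of Siegel and Shidlovskii}
The absolute Siegel lemma \cite{RoyThunder}, combined with Hadamard's inequality, has the following consequence.
\begin{lemma}[Roy--Thunder]\label{lem:siegel}
Consider $M$ homogeneous linear equations in $J>M$ unknowns, whose algebraic coefficients have joint height at most $h_0$.
They have a solution $y\in\Qbar^J$, with one coordinate equal to $1$, such that
\[
h(y)\leq\frac M{J-M}(h_0+\log J)+J.
\]
\end{lemma}
Next, let $g\in\bbC[[x]]^\mu$ be a column vector whose entries are linearly independent over $\bbC(x)$.
Suppose that $Tg'=Bg$, where $T$ is a nonzero polynomial and $B$ is a $\mu\times\mu$ polynomial matrix.
Let $q\geq1$ bound the degrees of $T$ and of the entries of $B$.
For a row vector $P\in\bbC[x]^\mu$, define
\[
P^{[0]}\coloneqq P,\qquad P^{[k+1]}\coloneqq T\,(P^{[k]})'+P^{[k]}B.
\]
Then $P^{[k]}g=(T\,d/dx)^k(Pg)$, and therefore
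\begin{equation}\label{eq:derived}
\deg P^{[k]}\leq\deg P+kq,\qquad\ord_0(P^{[k]}g)\geq\ord_0(Pg)-k.
\end{equation}
\begin{lemma}[Shidlovskii]\label{lem:shid}
There is a constant $C_0$, depending only on $g$, $T$ and $B$, with the following property.
If $P\neq0$, $\deg P\leq N$ and $\ord_0(Pg)>(\mu-1)N+C_0$, then $P^{[0]},\dots,P^{[\mu-1]}$ are linearly independent over $\bbC(x)$.
\end{lemma}
See \cite[Chapter 3]{Shidlovskii}, and \cite{BCY} for divergent series.
We recall the argument to make clear that the convergence of $g$ plays no role.
\begin{proof}
Suppose that $P^{[0]},\dots,P^{[\rho-1]}$ are independent and that $P^{[\rho]}$ lies in their span, where $1\leq\rho<\mu$.
This span is stable under $Q\mapsto TQ'+QB$.
Let $E$ be the $\rho\times\mu$ matrix formed by its basis in reduced row echelon form.

We first bound the degrees of the entries of $E$ independently of $P$.
Fix a disc on which $T$ does not vanish, and a fundamental matrix of $Ty'=By$ on it.
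For each solution $y$, the vector $Ey$ satisfies one and the same differential system of size $\rho$.
Hence $EY=0$ for a matrix $Y$ whose columns are $\mu-\rho$ independent solutions.
By Cramer's rule, the entries of $E$ outside the pivot columns are, up to sign, quotients of maximal minors of $Y$.
These minors lie in the finite-dimensional $\bbC$-vector space $W$ spanned by all minors of the fundamental matrix.
With respect to a fixed $\bbC(x)$-basis of $\bbC(x)W$, the elements of $W$ have coordinates of bounded degree.
A rational function which is a quotient of two elements of $W$ is a quotient of two such coordinates, so its degree is bounded.

Let $E_1$ be the first row of $E$.
After multiplication by a polynomial of bounded degree, the nonzero series $E_1g$ lies in a fixed finite-dimensional subspace of $\bbC[[x]]$.
Thus $\ord_0(E_1g)$ is bounded above.
Finally, the matrix with rows $P^{[0]},\dots,P^{[\rho-1]}$ equals $SE$, where $S$ is the nonsingular polynomial matrix formed by its pivot columns.
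From $(\det S)\,Eg=\adj(S)\,(P^{[k]}g)_{k<\rho}$ and \eqref{eq:derived}, we get
\[
\ord_0(Pg)-\mu\leq\deg\det S+\ord_0(E_1g)\leq(\mu-1)N+O(1).\qedhere
\]
\end{proof}

\section{Reduction to a height bound}
All our results follow from the next statement, whose proof occupies Section~\ref{sec:claim}.
\begin{claim}[Height bound]\label{claim}
There is a finite set $\Sigma\subset\Qbar$, containing $0$, with the following property.
For every $\varepsilon>0$, there is a constant $C_\varepsilon$ such that, for all large $n$, each root $\alpha\notin\Sigma$ of $f_n$ satisfies
\[
h(\alpha/\lambda)\leq C_\varepsilon+\varepsilon\,\frac{\log n}d,\qquad d\coloneqq[K(\alpha):K].
\]
\end{claim}
\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Let $\alpha\notin\Sigma$ be a root of $f_n$.
Since $1\leq d\leq n$, we have $(\log n)/d\leq\log(n/d)+1$.
Take $\varepsilon=|s|/8$ and compare Claim~\ref{claim} with Proposition~\ref{prop:lower}.
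This gives $\frac{|s|}8\log(n/d)=O(1)$, that is, $d\geq\eta_0n$ for a constant $\eta_0>0$.

At most $1/\eta_0$ irreducible factors of $f_n$ can therefore have a root outside $\Sigma$.
To bound the number of the others, we bound multiplicities.
The multiplicity of $0$ is $\kappa$.
Let $\mathcal L$ be a differential operator of order $r$ annihilating $f$, with polynomial coefficients of degree at most $q_0$.
Its polynomial solutions have bounded degree, so $\mathcal Lf_n\neq0$ for large $n$.
The polynomial $\mathcal Lf_n=-\mathcal L(f-f_n)$ has degree at most $n+q_0$ and is divisible by $x^{n-r}$, so it has at most $q_0+r$ nonzero roots, counted with multiplicity.
Hence a nonzero root of $f_n$ has multiplicity at most $q_0+2r$.
\end{proof}
\begin{lemma}\label{lem:newton}
Suppose that $\fp$ divides $\fd_n$ exactly once, and let $l$ be the least index with $\fp\mid\fd_l$.
Then $f_n$ has an irreducible factor over $K$ of degree at least $l-\kappa$, whose Galois group has order divisible by $l-\kappa$.
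\end{lemma}
\begin{proof}
The $\fp$-adic valuation of $c_k/c_\kappa$ is $0$ for $k=\kappa$, nonnegative for $k<l$, equal to $-1$ for $k=l$, and at least $-1$ for $k\leq n$.
So the Newton polygon of $f_n/c_\kappa$ has an edge from $(\kappa,0)$ to $(l,-1)$, and $f_n$ has a root of valuation $1/(l-\kappa)$.
In the field generated by this root, some prime above $\fp$ has ramification index divisible by $l-\kappa$.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\eta<\min(\eta_0,1)$.
By \eqref{eq:P} and Lemma~\ref{lem:newton}, for large $n$ we have $f_n=D_nG_n$ with $G_n$ irreducible and $\deg G_n\geq(1-\eta)n-\kappa$.
Then $\deg D_n<\eta_0n$, so all roots of $D_n$ lie in $\Sigma$.
Since $f_n\to f$ locally uniformly, Hurwitz's theorem gives $\ord_\sigma f_n\leq\ord_\sigma f$ for all $\sigma\in\Sigma$ and all large $n$.
Hence $D_n$ has bounded degree and $f/D_n$ is entire.
In particular, $D_n$ is constant if $f$ has no algebraic zero.

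Now assume that $c_0\neq0$ and $c_{k+1}/c_k\to0$.
If $\sigma\in\Sigma$ is a zero of $f$, then $\sigma\neq0$ and
\[
f_n(\sigma)=-\sum_{k>n}c_k\sigma^k=-c_{n+1}\sigma^{n+1}(1+o(1))\neq0
\]
for large $n$.
So $D_n$ is again constant.
\end{proof}
\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In (1) and (2), write $c_k=a_k/k!$.
Outside a finite set of primes $\fp$, all the $a_k$ are $\fp$-integral, $c_\kappa$ is a $\fp$-unit, and $\fp$ is unramified over the rational prime $p$ below it.
For such $\fp$ with $n/2<p\leq n$, the following holds:
\begin{equation}\label{eq:first}
\parbox{0.85\textwidth}{if $l$ is the least index in $[p,n]$ for which $a_l$ is a $\fp$-unit, then $\fp$ divides $\fd_n$ exactly once, and $l$ is the least index with $\fp\mid\fd_l$.}
\end{equation}

In case (1), the sequence $(a_k)$ is not eventually zero.
From some index on, it satisfies a linear recurrence over $K$, of some order $j\geq1$, with constant coefficients and nonzero last coefficient.
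Modulo a large prime $\fp$, this recurrence can be run backwards, so $a_p,\dots,a_{p+j-1}$ do not all vanish modulo $\fp$.
In case (2), $a_p$ is a unit at every large $p$.
In both cases \eqref{eq:P} follows from \eqref{eq:first} and the prime number theorem, and Theorem~\ref{thm:main} applies.
In case (1), the Lindemann--Weierstrass theorem shows that $f/\gcd_i(Q_i)$ has no nonzero algebraic zero.
Hence $D_n$ divides $x^\kappa\gcd_i(Q_i)$.

We turn to the Galois groups, where $\kappa=0$.
In case (1), let $p$ be a large prime that splits completely in a Galois number field containing $K$, the $\omega_i$ and the coefficients of the $Q_i$.
Modulo any prime above $p$,
\[
a_p\equiv\sum_iQ_i(0)\omega_i^p\equiv\sum_iQ_i(0)\omega_i\not\equiv0.
\]
Thus in both cases, by Chebotarev's theorem, there is a prime $p\in[0.6n,0.9n]$ for which \eqref{eq:first} holds with $l=p$.
The factor supplied by Lemma~\ref{lem:newton} is a constant multiple of $G_n$, because $D_n$ has bounded degree.
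Since $\eta$ may be taken as small as we like in the preceding proof, $\frac12\deg G_n<p\leq\deg G_n-3$ for large $n$.
The Galois group of $G_n$ is transitive and has order divisible by $p$, so it contains a $p$-cycle and is primitive.
By Jordan's theorem, it contains the alternating group.

In case (3), $c_k=(a)_k/((b)_k\,k!)$ and $c_{k+1}/c_k\to0$, so we need only check \eqref{eq:P}.
If $a-b$ is a nonnegative integer, then $f$ is a polynomial times $e^x$, and \eqref{eq:P} was checked above.
Assume otherwise, and take large primes $p\equiv\pm1$ modulo a common denominator of $a$ and $b$.
For $z\in\{a,b,1\}$, let $\theta_z\in(0,1]$ be congruent to $\pm z$ modulo $1$, with the same sign.
For $k\leq3p/2$, the valuation $v_p((z)_k)$ increases by one at indices $(\theta_z+i)p+O(1)$ with $i=0,1$, and nowhere else.
If $\theta_z=\theta_{z'}$, the larger of $z$ and $z'$ has its increase first.

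If $b\notin\bbZ$, choose the sign so that $\theta_b\leq\theta_a$.
Then $v_p(c_k)$ first becomes negative at $k=\theta_bp+O(1)$, and it is at least $-1$ for all $k<p$.
If $b\in\bbZ$, then $v_p(c_k)\geq0$ for $k\leq p-b$, while $v_p(c_p)=-1$ and $v_p(c_k)\geq-1$ for $k\leq3p/2$.
In either situation, \eqref{eq:P} follows from the prime number theorem for arithmetic progressions.
\end{proof}

\section{Proof of the height bound}\label{sec:claim}
\subsection{Auxiliary polynomials}
For $m\geq0$, let $V_m\subset K((x))$ be the $K(x)$-span of the monomials of degree at most $m$ in $f,f',\dots,f^{(r-1)}$.
It is stable under $d/dx$, and $1\leq\dim V_m\leq(m+1)^r$.
As this growth is only polynomial, we can fix $m\geq1$ with
\[
\dim V_{m-1}\geq\frac9{10}\dim V_m.
\]

Suppose first that $1\in fV_{m-1}$.
Then $Q(x)=f\,\Psi(x,f,\dots,f^{(r-1)})$ for a nonzero $Q\in K[x]$ and a polynomial $\Psi$ over $K$.
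Let $\Sigma$ be the set of roots of $xQ(x)$, and put
\[
\Theta\coloneqq Q,\qquad\Theta^*\coloneqq Q-f_n\,\Psi(x,f_n,\dots,f_n^{(r-1)}).
\]
Then $x^{n-r}\mid\Theta^*$, and $\Theta(\alpha)=\Theta^*(\alpha)\neq0$ at every root $\alpha\notin\Sigma$ of $f_n$.
Lemmas~\ref{lem:size} and~\ref{lem:two} give $h(\alpha/\lambda)=O(1)$, which settles this case.

From now on, assume that $1\notin fV_{m-1}$.
Put $\mu\coloneqq\dim V_m$ and $\nu\coloneqq\mu-\dim V_{m-1}$, so that
\[
1\leq\nu\leq\mu/10.
\]
Choose a basis $g_1,\dots,g_\mu$ of $V_m$ consisting of monomials in $f,\dots,f^{(r-1)}$, such that $g_1=1$ and such that $g_{\nu+1},\dots,g_\mu$ form a basis of $fV_{m-1}$ and each contain the factor $f$.
These series have coefficients in $K$, so they remain linearly independent over $\bbC(x)$.
The column vector $g=(g_j)$ satisfies a system $Tg'=Bg$ as in Lemma~\ref{lem:shid}, with $T$ and $B$ defined over $K$.
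We take $\Sigma$ to be the set of roots of $xT(x)$.

Let $\widetilde g_j$ be the polynomial obtained from the monomial $g_j$ on replacing $f$ by $f_n$, and put $M\coloneqq n-r$.
Then
\begin{equation}\label{eq:tilde}
\widetilde g_1=1,\qquad\widetilde g_j\equiv g_j\pmod{x^M},\qquad f_n\mid\widetilde g_j\ \text{ for }j>\nu,\qquad H(\widetilde g_1,\dots,\widetilde g_\mu)=O(n).
\end{equation}

Fix a real number $\delta$ with $0<\delta\leq1/(2q)$, to be chosen at the end, and set
\[
N\coloneqq\left\lfloor\frac M{\mu-\delta}\right\rfloor.
\]
Since $\mu\geq10$ and $\delta\leq1/2$, we have
\begin{equation}\label{eq:N}
N\leq\frac n9,\qquad2\nu N\leq\frac n4,\qquad\mu N-M\leq\delta N.
\end{equation}
We look for a nonzero $P=(P_1,\dots,P_\mu)\in\Qbar[x]^\mu$ of degree at most $N$ with $\ord_0(Pg)\geq M$.
Take the coefficients of the polynomials $P_j(\lambda x)$ as unknowns.
We then have $M$ linear equations in $J=\mu(N+1)$ unknowns, and $J-M>\delta(N+1)$, so that $M/(J-M)<\mu/\delta$.
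The coefficients of these equations are coefficients of the $\widetilde g_j(\lambda x)$, and their joint height is $O(n)$ by \eqref{eq:tilde}.
Lemma~\ref{lem:siegel} therefore supplies such a $P$ with
\begin{equation}\label{eq:HP}
H(P_1,\dots,P_\mu)=O(n),
\end{equation}
where the implied constant depends on $\delta$.

Because $M\geq(\mu-1)N+N/2$, Lemma~\ref{lem:shid} shows that, for large $n$,
\[
\Delta\coloneqq\det\bigl(P^{[0]},\dots,P^{[\mu-1]}\bigr)\neq0.
\]
By \eqref{eq:derived}, we have $\deg\Delta\leq\mu N+O(1)$.
Since $g_1=1$, the first column of this determinant can be replaced by the series $P^{[k]}g$ without changing its value, and so $\ord_0\Delta\geq M-\mu$.
In view of \eqref{eq:N}, the polynomial $\Delta$ has at most $\delta N+O(1)$ nonzero roots, counted with multiplicity.

\subsection{Evaluation at a root}
Let $\alpha\notin\Sigma$ be a root of $f_n$, of degree $d$ over $K$.
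Its $d$ conjugates over $K$ are again roots of $f_n$ outside $\Sigma$.
They all give the same value of $h(\alpha/\lambda)$, because the conjugates of $\lambda$ differ from $\lambda$ by roots of unity.
We may therefore replace $\alpha$ by a conjugate at which $\Delta$ vanishes to the least order $t$.
With $\ell\coloneqq t+\mu$, this gives
\begin{equation}\label{eq:ell}
\ell\leq\frac{\delta N}d+O(1).
\end{equation}
For large $n$, it follows that $q\ell\leq N$, and so $\deg P^{[k]}\leq2N\leq n$ for $k\leq\ell$.
\begin{lemma}\label{lem:span}
The vectors $P^{[k]}(\alpha)$ with $0\leq k<\ell$ span $\Qbar^\mu$.
\end{lemma}
\begin{proof}
Put $\mathcal D\coloneqq T\,d/dx$, so that $\mathcal DP^{[k]}=P^{[k+1]}-P^{[k]}B$.
For a determinant $Z=\det(P^{[k_1]},\dots,P^{[k_\mu]})$, we obtain
\[
\mathcal DZ=\sum_{i=1}^\mu\det\bigl(P^{[k_1]},\dots,P^{[k_i+1]},\dots,P^{[k_\mu]}\bigr)-(\tr B)Z.
\]
By induction, $\mathcal D^t\Delta$ is a combination, with polynomial coefficients, of such determinants with all $k_i<\ell$.
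Since $(\mathcal D^t\Delta)(\alpha)=T(\alpha)^t\Delta^{(t)}(\alpha)\neq0$, one of them does not vanish at $\alpha$.
\end{proof}
We next estimate the heights of these vectors.
By (H3), in passing from $P^{[k]}$ to $P^{[k+1]}$ with $k<\ell$, the largest $v$-norm of an entry is multiplied by at most
\[
\gamma_v\coloneqq(n+\mu)^{\epsilon_v}\max(1,|\lambda|_v^{-1})\max\Bigl(1,\|T\|_v,\max_{i,j}\|B_{ij}\|_v\Bigr).
\]
By (H2), we have $\sum_vw_v\log\gamma_v\leq C_1\log n$, with a constant $C_1>0$ that \emph{does not depend on} $\delta$.
Let $\mathcal P$ consist of the $\widetilde g_j$ and of all entries of the $P^{[k]}$ with $k<\ell$.
Then \eqref{eq:tilde}, \eqref{eq:HP} and \eqref{eq:ell} give
\begin{equation}\label{eq:Hfamily}
H(\mathcal P)\leq O(n)+C_1\delta\,\frac{N\log n}d.
\end{equation}

By Lemma~\ref{lem:span}, there are indices $k_1,\dots,k_\nu<\ell$ such that
\[
\Theta\coloneqq\det\bigl(P_j^{[k_i]}\bigr)_{1\leq i,j\leq\nu}
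\]
does not vanish at $\alpha$.
Let $\Theta^*$ be the determinant obtained from $\Theta$ on replacing the first column by the polynomials
\[
R_i\coloneqq\sum_{j=1}^\mu P_j^{[k_i]}\,\widetilde g_j\qquad(1\leq i\leq\nu).
\]
Here we use the fact that $\alpha$ is a root of $f_n$.
By \eqref{eq:tilde}, we have $\widetilde g_1(\alpha)=1$ and $\widetilde g_j(\alpha)=0$ for $j>\nu$.
So at $x=\alpha$, the new column is the old one plus a combination of the other columns, and
\[
\Theta^*(\alpha)=\Theta(\alpha)\neq0.
\]
Furthermore, $R_i\equiv P^{[k_i]}g\pmod{x^M}$.
Hence \eqref{eq:derived} and \eqref{eq:N} show that, for large $n$,
\[
\deg\Theta\leq2\nu N\leq\frac n4,\qquad\ord_0\Theta^*\geq M-\ell\geq n-r-\frac n9\geq\frac{3n}4.
\]
Both $\Theta$ and $\Theta^*$ are sums of a bounded number of signed products of at most $\nu+1\leq2\nu$ members of $\mathcal P$.
By (H1), \eqref{eq:N} and \eqref{eq:Hfamily},
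\[
H(\Theta,\Theta^*)\leq O(n)+\frac{C_1\delta}4\cdot\frac{n\log n}d.
\]
Lemma~\ref{lem:two} now yields
\[
h(\alpha/\lambda)\leq O(1)+\frac{C_1\delta}2\cdot\frac{\log n}d.
\]
Neither $C_1$ nor $\Sigma$ depends on $\delta$, so we may take $\delta=\min\bigl(1/(2q),\,2\varepsilon/C_1\bigr)$.
This establishes Claim~\ref{claim}, and with it Theorems~\ref{thm:degree} and~\ref{thm:main} and Corollary~\ref{cor:examples}.

\subsection*{Use of AI}
The arguments and the text of this paper were produced by an AI model.

\end{document}
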